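\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\rU}{\mathrm U}
\newcommand{\hU}{\widehat{\mathrm U}}
\newcommand{\Y}{\mathscr Y}
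\newcommand{\tY}{\widetilde{\mathscr Y}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\bB}{\mathbf B}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\bfZ}{\mathbf Z}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfh}{\mathsf h}
\newcommand{\sfx}{\mathsf x}
\newcommand{\sfz}{\mathsf z}
\newcommand{\tD}{\widetilde D}
\newcommand{\tS}{\widetilde S}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\lle}{\leqslant}
\newcommand{\gge}{\geqslant}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sdet}{sdet}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title[Shifted twisted Yangians of mixed type]{Shifted twisted Yangians of mixed type and\\ all finite $W$-algebras of types B, C and D}
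\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a presentation by generators and relations of the finite $W$-algebra of an arbitrary nilpotent element in an orthogonal or symplectic Lie algebra. To do so we introduce shifted twisted Yangians in which diagonal blocks of types AI and AII occur together, and we construct PBW bases for them and for their truncations. The isomorphism from the truncation to the finite $W$-algebra is explicit: it is read off from one Gauss decomposition over a completed enveloping algebra. For even nilpotent elements the truncations are those of Lu, Peng, Tappeiner, Topley and Wang. In particular their isomorphism theorem holds without restriction in type {\sf D}, and their conjecture on Pfaffian generators is true.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{History}
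Let $e$ be a nilpotent element of a complex reductive Lie algebra $\g$. The finite $W$-algebra $\rU(\g,e)$ is a filtered quantization of the Slodowy slice at $e$ \cite{Pr02,GG02}. It is defined as a space of invariants, and finding generators and relations for it is a basic problem. For $\g=\gl_M$ this was solved by Brundan and Kleshchev \cite{BK06}, who identified $\rU(\g,e)$ with a truncated shifted Yangian by means of the parabolic presentations of \cite{BK05}.

For orthogonal and symplectic $\g$ the answer has been known only for some Jordan types. If all Jordan blocks have one size, then $\rU(\g,e)$ is a quotient of Olshanski's twisted Yangian; this is due to Ragoucy \cite{Ra01} at the Poisson level and to Brown \cite{Br09} at the quantum level. Premet \cite{Pr07} treated the minimal orbit. Tappeiner and Topley \cite{TT24} gave Poisson presentations of many non-rectangular slices, using the Drinfeld presentation of Lu, Wang and Zhang \cite{LWZ23}.

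The most general earlier result that we know of is that of Lu, Peng, Tappeiner, Topley and Wang \cite{LPTTW}. It concerns even $e$, for which all Jordan block sizes have the same parity. They define truncated shifted twisted Yangians $\Y^\pm_{N,\ell}(\sigma)$ of types AI and AII, and prove that $\Y^\pm_{N,\ell}(\sigma)\cong\rU(\g,e)$ in types {\sf B} and {\sf C}, and for two Jordan blocks in type {\sf D} \cite[Thm.~F]{LPTTW}. Their isomorphism comes from the uniqueness of a universal quantization and is not given by formulas. They reduce the other even cases in type {\sf D} to a conjecture about the center, and they leave non-even $e$ as an open question. Lu, Wang and Weekes \cite{LWW25} later extended shifted twisted Yangians to quasi-split {\sf ADE} types; their link with finite $W$-algebras passes through \cite{LPTTW} and again requires evenness.

A second line of work produces explicit elements. De Sole, Kac and Valeri \cite{DKV18} attached to the largest Jordan blocks of any $e$ a Lax operator with coefficients in $\rU(\g,e)$, and showed that it satisfies a reflection equation. Brown \cite{Br24} found further invariants of this kind, and obtained a generating set, without relations, for even $e$.

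Here we give a presentation, together with an explicit isomorphism, for every nilpotent element in types {\sf B}, {\sf C} and {\sf D}.

\subsection{Shifted twisted Yangians of mixed type}\label{ss:data}
Let $V$ be a complex vector space of dimension $M$ with a nondegenerate form satisfying $\langle x,y\rangle=\eps\langle y,x\rangle$, where $\eps=\pm1$. Let $\g$ be the Lie algebra of this form. We write the Jordan type of a nilpotent $e\in\g$ as
\[
\la=(p_1^{\mu_1},\dots,p_n^{\mu_n}),\qquad 0<p_1<\dots<p_n,\qquad \mu_a>0,
\]
and put $d_a=p_{a+1}-p_a$ and $\eps_a=(-1)^{p_a-1}\eps$. The multiplicity $\mu_a$ is even whenever $\eps_a=-1$. We may therefore fix invertible $\mu_a\times\mu_a$ matrices $G_a$ with $G_a^t=\eps_aG_a$.

In Definition~\ref{def:Y} we introduce an algebra $\tY_\la$ generated by the entries of the coefficients of
\begin{equation}\label{gens}
H_a(u)=u^{p_a}\Big(G_a+\sum_{r\gge1}H_a^{(r)}u^{-r}\Big)\quad(1\lle a\lle n),\qquad
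B_a(u)=\sum_{r\gge1}B_a^{(r)}u^{-r}\quad(1\lle a<n).
\end{equation}
These are matrices of sizes $\mu_a\times\mu_a$ and $\mu_{a+1}\times\mu_a$. We also introduce its truncation $\Y_\la$, in which $H_1(u)$ is a polynomial. The block $H_a$ has type AI if $\eps_a=1$ and type AII if $\eps_a=-1$. When $d_a$ is odd, adjacent blocks have different types, and the shift $d_a/2$ between them is not an integer.

For $a<c$ define root vectors recursively by
\[
B^{(r)}_{a+1,a;ij}=B^{(r)}_{a;ij},\qquad B^{(r)}_{c+1,a;ij}=\big[B^{(1)}_{c;i1},B^{(r)}_{c,a;1j}\big].
\]
The \emph{PBW generators} are the following elements, for $r\gge1$:
\begin{equation}\label{pbw}
H^{(r)}_{a;ij}\ \ (i>j),\qquad H^{(r)}_{a;ii}\ \ \big((-1)^r=\eps_a\big),\qquad B^{(r)}_{c,a;ij}\ \ (a<c).
\end{equation}

\begin{alphatheorem}[PBW bases, Theorem~\ref{thm:iso} and Corollary~\ref{cor:pbw}]\label{thmA}
The ordered monomials in the elements \eqref{pbw} form a basis of $\tY_\la$. The ordered monomials in those with $r\lle p_a$ form a basis of $\Y_\la$.
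\end{alphatheorem}

\subsection{The isomorphism with finite $W$-algebras}
Complete $e$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$. Choose a basis of $V=fV\oplus\ker e$ divided into blocks $I_0,I_1,\dots,I_n$, where $I_0$ spans $fV$ and $I_a$ spans the highest weight vectors of weight $p_a-1$. Put $m_a=|I_0|+\dots+|I_a|$. Let $A(u)$ be the evaluation matrix \eqref{A} of the twisted Yangian of $\g$, written in this basis. Over a suitable completion of $\rU(\g)$ it has a block Gauss decomposition $A=FDE$. The completion acts on the module $Q=\rU(\g)\bar1$ inside which $\rU(\g,e)$ is defined. A superscript $-$ will denote the part of a series that involves negative powers of $u$.

\begin{alphatheorem}[Theorem~\ref{thm:iso}]\label{thmB}
For every nilpotent element $e$ of $\g=\mathfrak{so}_M$ or $\mathfrak{sp}_M$, the formulas
\begin{equation}\label{Phi}
H_a(u)\longmapsto D_a\big(u-\tfrac{m_{a-1}}2\big)\bar1,\qquad
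B_a(u)\longmapsto F_{a+1,a}\big(u-\tfrac{m_a}2\big)^-\,\bar1
\end{equation}
define an algebra isomorphism $\Phi:\Y_\la\to\rU(\g,e)$. The Kazhdan filtration corresponds to the filtration in which $H_a^{(r)}$ has degree $2r$ and $B^{(r)}_{c,a}$ has degree $2r+p_c-p_a$.
\end{alphatheorem}

Three observations make this work. First, when the reflection equation is written with the ordinary transpose, it does not distinguish type AI from type AII, so neither do the relations between Gauss components. Second, these relations survive the removal of the nonnegative powers of $u$ from $F_{a+1,a}$. Third, the failure of $F_{a+1,a}$ to be invariant lies entirely in those powers. The extra block $I_0$ supplies the symmetry and truncation relations.

The idea of applying quasideterminants of $A(u)$ to $\bar1$ in a completed algebra is that of \cite{DKV18}, whose Lax operator is, up to conventions, our last block $D_n$. The invariants of \cite[Thm.~1.1]{Br24} are of the same kind as the images of our $B_{n-1}^{(r)}$.

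\subsection{Even nilpotent elements and the Pfaffian}
When every $d_a$ is even, $\Y_\la$ turns out to be the algebra $\Y^\pm_{N,\ell}(\sigma)$. This settles the cases left open in \cite[Thm.~F]{LPTTW}, as well as \cite[Conjectures~12.8 and~12.12]{LPTTW}.

\begin{alphatheorem}[Theorems~\ref{thm:even} and~\ref{thm:pf}]\label{thmC}
For every even nilpotent element in types {\sf B}, {\sf C} and {\sf D} there is an isomorphism $\Y^\pm_{N,\ell}(\sigma)\cong\rU(\g,e)$ taking the doubled canonical filtration to the Kazhdan filtration. If $\g=\mathfrak{so}_{2m}$, then $\Y^\pm_{N,\ell}(\sigma)$ has a Pfaffian generator, and its center is a polynomial algebra on generators of canonical degrees $2,4,\dots,2m-2$ and $m$.
\end{alphatheorem}

\subsection{Organization}
Section~\ref{sec:gauss} derives the relations between the Gauss components of a solution of the reflection equation. Section~\ref{sec:Y} defines $\tY_\la$ and $\Y_\la$ and shows that the PBW monomials span them. Section~\ref{sec:W} constructs $\Phi$, and Section~\ref{sec:iso} proves Theorems~\ref{thmA} and~\ref{thmB}. Theorem~\ref{thmC} is proved in Section~\ref{sec:even}, the only section that relies on results of \cite{LPTTW}.

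\section{Reflection matrices and Gauss decomposition}\label{sec:gauss}

In this section we study solutions of the reflection equation with no condition on their leading term. Their entries may contain infinitely many positive powers of $u$.

\subsection{Series}
Let $R$ be a $\bC$-algebra with an exhaustive increasing $\frac12\bZ$-filtration, called \emph{weight}, for which it is separated and complete. Give the central variables $u,v,\dots$ weight $2$, and let $R\{u,v,\dots\}$ be the completion of $R[u^{\pm1},v^{\pm1},\dots]$. An algebra for which no weight is specified is placed in weight $0$; then $R\{u\}=R((u^{-1}))$. For $c\in\bC$, the substitutions $u\mapsto\pm u+c$ and $v\mapsto\pm u+c$ are continuous homomorphisms. The elements $u\pm v+c$ are central non-zero-divisors, so we may use them as denominators.

For $x(u)=\sum_{r\in\bZ}x_ru^{-r}$ put $x^-(u)=\sum_{r\gge1}x_ru^{-r}$ and $\Res_u x=x_1$. We call $x$ \emph{regular} if $x^-=0$. The operation $x\mapsto x^-$ commutes with $u\mapsto\pm u+c$. The divided differences
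\[
x[u,v]=\frac{x(u)-x(v)}{u-v},\qquad x[u,v,w]=\frac{x[u,w]-x[v,w]}{u-v}
\]
lie in $R\{u,v,w\}$ and are symmetric in their arguments. The part of $x[u,v]$ that involves negative powers of $v$ is
\begin{equation}\label{dd}
x^-[u,v]=-\sum_{r,s\gge1}x_{r+s-1}u^{-r}v^{-s}.
\end{equation}

\subsection{Reflection matrices}
A square matrix $S(u)=(s_{ij}(u))$ over $R\{u\}$ is a \emph{reflection matrix} if
\begin{multline}\label{RE}
(u^2-v^2)[s_{ij}(u),s_{kl}(v)]=(u+v)\big(s_{kj}(u)s_{il}(v)-s_{kj}(v)s_{il}(u)\big)\\
-(u-v)\big(s_{ik}(u)s_{jl}(v)-s_{ki}(v)s_{lj}(u)\big)+s_{ki}(u)s_{jl}(v)-s_{ki}(v)s_{jl}(u).
\end{multline}
This property passes to principal submatrices and to multiples by scalar series. With $P=\sum e_{ij}\otimes e_{ji}$, $P'=\sum e_{ij}\otimes e_{ij}$, $x=u-v$ and $y=u+v$, it reads
\begin{equation}\label{REm}
(1-P/x)\,S_1(u)\,(1+P'/y)\,S_2(v)=S_2(v)\,(1+P'/y)\,S_1(u)\,(1-P/x).
\end{equation}
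We put $S^\sharp(u)=S(-u)+2uS(-u)^t$. A tuple $b=(b_k(u))$ is an \emph{$S$-vector} if
\begin{equation}\label{vec}
[b_k(v),s_{ij}(u)]=s_{ik}(u)\,b_j[-u,v]+b_i[u,v]\,s_{kj}(u).
\end{equation}
By \eqref{dd}, if $b$ is an $S$-vector then so is $b^-$. A tilde over a matrix denotes its inverse. The next lemma is standard for power series; see \cite[Ch.~2]{Mol07}.

\begin{lem}\label{lem:basic}
Let $S$ be an invertible reflection matrix of size $N$.
\begin{enumerate}
\item $\tS(-u-\frac N2)$ is a reflection matrix.
\item There is $c(u)\in R\{u\}$ with $S^\sharp(u)=c(u)S(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), invert \eqref{REm}. The inverse of $1-P/x$ is proportional to $1+P/x$, and the inverse of $1+P'/y$ is $1-P'/(y+N)$.

For (2), substitute $(-u,u)$ for $(u,v)$ in \eqref{RE}. This gives $S^\sharp_{ki}(u)s_{jl}(u)=s_{ki}(u)S^\sharp_{jl}(u)$. Multiply on the left by $\tilde s_{ik}(u)$ and sum over $k$.
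\end{proof}

\subsection{Two blocks}\label{ss:two}
Let $S$ be an invertible reflection matrix with index set $I\sqcup J$, where $m=|I|>0$. Assume that $D=S_{II}$ is invertible, and write
\[
S=\begin{pmatrix}D&DE\\FD&D'+FDE\end{pmatrix},\qquad
\tS=\begin{pmatrix}\tD+E\tD'F&-E\tD'\\-\tD'F&\tD'\end{pmatrix}.
\]
The matrices $\kappa=\binom{-E}{1}$ and $\kappa'=(-F,1)$ satisfy $S\kappa=\binom0{D'}$ and $\kappa'S=(0,D')$. For any derivation $\delta$, applied entrywise, we have
\begin{equation}\label{der}
\delta F=\kappa'(\delta S)_{\bullet I}\tD,\qquad \delta E=\tD(\delta S)_{I\bullet}\,\kappa,\qquad \delta D'=\kappa'(\delta S)\kappa,
\end{equation}
where $\bullet$ stands for all indices. Put
\[
\bK(u)=\tD(-u-\tfrac m2),\quad \bH(u)=D'(u-\tfrac m2),\quad \bB(u)=F(u-\tfrac m2),\quad \bfZ_{ij,kl}(u)=\bK_{ij}(-u)\bH_{kl}(u).
\]
For the twisted Yangian of type AI, parts (1)--(4) below are \cite[Prop.~5.1]{LPTTW}; see also \cite{LWZ23}. We follow the same computation, in a form that uses nothing but invertibility.

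\begin{prop}\label{prop:two}\
\begin{enumerate}
\item $\bK$ and $\bH$ are reflection matrices, and $[\bK_{ij}(u),\bH_{kl}(v)]=0$.
\item $E(u)=F(-u-m)^t$.
\item The rows of $\bB$ are $\bK$-vectors, and its columns are $\bH$-vectors.
\item $[\bB_{ij}(u),\bB_{kl}(v)]=\bfZ_{jl,ki}[-u,v]-(u-v)\,\bB_{kj}[u,v]\,\bB_{il}[u,v]$.
\item $\bK^\sharp_{ij}(u)\bH_{kl}(u)=\bK_{ij}(u)\bH^\sharp_{kl}(u)$.
\end{enumerate}
\end{prop}

\begin{proof}
Lemma~\ref{lem:basic}(1) applied to $D$ shows that $\bK$ is a reflection matrix. For $\bH$, apply it to $S$ and then to the lower corner of the result.

Multiply \eqref{REm} on both sides by $\tS_2(v)$. We get $\Lambda(1+P'/y)=(1+P'/y)\Gamma$, where the entries in row $(i,k)$ and column $(j,l)$ are
\begin{align*}
\Lambda^{ik}_{jl}&=\tilde s_{kl}(v)s_{ij}(u)-x^{-1}\delta_{il}\big(\tS(v)S(u)\big)_{kj},\\
\Gamma^{ik}_{jl}&=s_{ij}(u)\tilde s_{kl}(v)-x^{-1}\delta_{jk}\big(S(u)\tS(v)\big)_{il}.
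\end{align*}
Let $i\in I$ and $k\in J$. Row $(i,k)$ of $P'$ vanishes, so for all $j,l$ we have
\begin{equation}\label{master}
\Lambda^{ik}_{jl}-\Gamma^{ik}_{jl}=\delta_{jl}X_{ik},\qquad\text{where } yX_{ik}=-\sum_p\Lambda^{ik}_{pp}.
\end{equation}
The matrix products that occur here are
\begin{align*}
\big(\tS(v)S(u)\big)_{J\bullet}&=\tD'(v)\Big(xF[u,v]D(u)\big(1,E(u)\big)+\big(0,D'(u)\big)\Big),\\
\big(S(u)\tS(v)\big)_{I\bullet}&=D(u)\Big(\big(\tD(v),0\big)+xE[u,v]\tD'(v)\big(-F(v),1\big)\Big).
\end{align*}

For $j\in I$ and $l\in J$, \eqref{master} says that $D_{ij}(u)$ and $\tD'_{kl}(v)$ commute. This completes (1). Next replace $\Lambda^{ik}_{pp}$ by $\Gamma^{ik}_{pp}+X_{ik}$, for $p\in I$, in the formula for $X_{ik}$. We obtain
\[
(y+m)X_{ik}=\sum_{p\in I,\,q\in J}D_{ip}(u)\tD'_{kq}(v)\big(F_{qp}(v)-E_{pq}(u)\big).
\]
Setting $v=-u-m$ gives (2). Hence $X_{ik}=\sum_{p,q} D_{ip}(u)\tD'_{kq}(v)\Xi_{pq}$, where $\Xi_{pq}=F_{qp}[-u-m,v]$.

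Take $j,l\in I$ in \eqref{master} and cancel $\tD'(v)$ on the left. Then take $j,l\in J$ and cancel $D(u)$. The results are
\begin{align}
[D_{ij}(u),F_{kl}(v)]&=\delta_{il}\big(F[u,v]D(u)\big)_{kj}+\delta_{jl}\sum_pD_{ip}(u)\Xi_{pk},\label{DF}\\
[E_{ij}(u),\tD'_{kl}(v)]&=\delta_{jk}\big(E[u,v]\tD'(v)\big)_{il}-\delta_{jl}\sum_q\tD'_{kq}(v)\Xi_{iq}.\label{ED}
\end{align}
Passing to the inverse matrices, we get
\begin{align}
[\tD_{ij}(u),F_{kl}(v)]&=-\tD_{il}(u)F_{kj}[u,v]-\Xi_{ik}\tD_{lj}(u),\label{DF2}\\
[D'_{kl}(v),E_{ij}(u)]&=D'_{kj}(v)E_{il}[u,v]-\Xi_{ik}D'_{jl}(v).\label{ED2}
\end{align}
For $j\in J$ and $l\in I$, \eqref{master} reads
\begin{multline*}
\sum_{p,q}D_{ip}(u)\Big(E_{pj}(u)\tD'_{kq}(v)-\delta_{jk}\big(E[u,v]\tD'(v)\big)_{pq}\Big)F_{ql}(v)\\
-\sum_{p,q}\tD'_{kq}(v)\Big(F_{ql}(v)D_{ip}(u)+\delta_{il}\big(F[u,v]D(u)\big)_{qp}\Big)E_{pj}(u)\\
=x^{-1}\delta_{il}\big(\tD'(v)D'(u)\big)_{kj}-x^{-1}\delta_{jk}\big(D(u)\tD(v)\big)_{il}.
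\end{multline*}
Rewrite the two large brackets by \eqref{ED} and \eqref{DF}, and cancel $D(u)\otimes\tD'(v)$ on the left. This gives
\begin{equation}\label{EF}
[E_{ij}(u),F_{kl}(v)]=\big(\tD_{il}D'_{kj}\big)[u,v]+(y+m)\,\Xi_{ik}\Xi_{lj}.
\end{equation}
Substitute $(-u-\frac m2,v-\frac m2)$ for $(u,v)$ in \eqref{DF2} and \eqref{EF}, and $(-v-\frac m2,u-\frac m2)$ in \eqref{ED2}. In view of (2), we obtain (3) and (4).

For (5), put $v=-u-m$ in \eqref{REm}. Multiply row $(i,k)$ on the left by $\tD_{ik}(v)$ and sum over $i,k\in I$. In column $(j,l)$ the right side becomes $\eta_{jl}-x^{-1}\eta_{lj}$, where
\[
\eta_{jl}=\sum_{i\in I}\big(1,E(v)\big)_{il}\,s_{ij}(u)-s_{lj}(u).
\]
By (2), $\eta_{jl}=-D'_{lj}(u)$ if $j,l\in J$, and $\eta_{jl}=0$ otherwise. Now multiply both sides on the right by $1\otimes\kappa(v)$ and use $S\kappa=\binom0{D'}$. For $j,l\in J$ we get
\[
\frac1m\sum_{i,k\in I}\tD_{ik}(v)\big(D_{ik}(u)-x^{-1}D_{ki}(u)\big)\,D'_{jl}(v)=D'_{lj}(u)-x^{-1}D'_{jl}(u).
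\]
With $v=w-\frac m2$, so that $x=-2w$, this says that
$\frac1m\tr\big(\bK^\sharp(w)\bK(w)^{-1}\big)\,\bH(w)=\bH^\sharp(w)$.
By Lemma~\ref{lem:basic}(2) we have $\bK^\sharp=c\bK$ for some $c$. Therefore $\bH^\sharp=c\bH$ with the same $c$, and (5) follows from (1).
\end{proof}

\subsection{Three blocks and Serre relations}
The relations that involve three blocks all come from the following lemma. We keep the notation of \S\ref{ss:two}, and write $b_k^{(r)}$ and $\bB^{(r)}$ for coefficients of $u^{-r}$.

\begin{lem}\label{lem:three}
Let $b$ be an $S$-vector, and let $r,s\gge1$.
\begin{enumerate}
\item For $i\in J$ and $j,k\in I$ we have $[b_k^{(r)},\bB^{(s)}_{ij}]=\delta_{jk}C_i^{r,s}$, where $C_i^{r,s}$ does not depend on $j$, and
\[
C_i^{r,s+1}-C_i^{r+1,s}-\tfrac m2C_i^{r,s}=\sum_{p\in I}\bB_{ip}^{(s)}b_p^{(r)}.
\]
\item Suppose that $I=\{1\}$. For scalars $\alpha_i$ $(i\in J)$ put $X=\sum\alpha_i\bB_{i1}$ and $Y=\sum\alpha_i\alpha_k\bfZ_{11,ik}$. Then
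\[
\big[[b_1^-(w),X^{(r)}],X^{(r)}\big]=(-1)^{r-1}\Res_v\,v^{2r-2}\,Y(v)\,b_1^-[v-\tfrac12,w].
\]
\end{enumerate}
\end{lem}

\begin{proof}
Apply \eqref{der} to $\delta=\ad b_k(w)$, using \eqref{vec}. For $k\in I$ we get $\delta D'=0$ and
\begin{equation}\label{bF}
[b_k(w),F_{ij}(u)]=\delta_{jk}\Big(b_i[u,w]-\sum_{p\in I}F_{ip}(u)\,b_p[u,w]\Big).
\end{equation}
The product of the large bracket with $u-w$ is $\sum_pF_{ip}(u)b_p(w)$, up to series in one variable. Replacing $u$ by $u-\frac m2$ and taking the coefficient of $w^{-r}u^{-s}$ gives (1).

Let $I=\{1\}$. Comparing the formulas for $\delta E$ when $k=1$ and when $k\in J$, we find
\begin{equation}\label{bE}
[b_k(w),E_{1i}(u)]=E_{1k}(u)\,[b_1(w),E_{1i}(u)]+\tD(u)D'_{ki}(u)\,b_1[u,w]\qquad(i,k\in J).
\end{equation}
Put $\beta(t)=b_1(t-\frac12)$, $\gamma(t)=\sum\alpha_ib_i(t-\frac12)$ and $\Delta=X(u)-X(v)$. The series $Y$ is even, by Proposition~\ref{prop:two}(5). From \eqref{bF}, \eqref{bE} and Proposition~\ref{prop:two}(2),(4) we obtain
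\begin{align*}
[\beta(t),X(v)]&=\gamma[v,t]-X(v)\beta[v,t],\\
[\gamma(t),X(v)]&=X(v)\,[\beta(t),X(v)]+Y(v)\beta[-v,t],\\
[X(u),X(v)]&=Y[-u,v]-\Delta^2/(u-v).
\end{align*}
It follows that
\[
[\gamma(t)-X(u)\beta(t),X(v)]=Y(v)\beta[-v,t]-Y[-u,v]\beta(t)-\Delta\big(\gamma[v,t]-X(v)\beta[v,t]\big)+\frac{\Delta^2}{u-v}\beta(t).
\]
Take the divided difference in $t$ at the points $u,w$:
\begin{multline*}
\big[[\beta(w),X(u)],X(v)\big]=Y(v)\beta[-v,u,w]-Y[-u,v]\beta[u,w]\\
-\Delta\big(\gamma[u,v,w]-X(v)\beta[u,v,w]\big)+\frac{\Delta^2}{u-v}\beta[u,w].
\end{multline*}
Add the same identity with $u$ and $v$ exchanged. The second lines contribute $-\Delta^2\beta[u,v,w]+\Delta^2\beta[u,v,w]=0$. With $g(v)=Y(v)\beta[v,w]$, the remaining terms on the right add up to
\[
\frac{g(v)-g(-v)+g(u)-g(-u)}{u+v}=g[-u,v]+g[-v,u].
\]
Take the coefficient of $u^{-r}v^{-r}$, replace $w$ by $w+\frac12$, and keep the negative powers of $w$. By \eqref{dd} the result is (2).
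\end{proof}

\section{Shifted twisted Yangians of mixed type}\label{sec:Y}

In this section we state the defining relations, verify them for Gauss components, and prove that the PBW monomials span.

\subsection{The relations}\label{ss:rel}
Consider invertible $\mu_a\times\mu_a$ matrices $H_a(u)$ for $1\lle a\lle n$, and $\mu_{a+1}\times\mu_a$ matrices $B_a(u)=\sum_{r\gge1}B_a^{(r)}u^{-r}$ for $1\lle a<n$, with entries in $R\{u\}$. Put
\[
K_a(u)=H_a(-u-\tfrac{\mu_a}2)^{-1},\qquad Z_{a;ij,kl}(u)=K_{a;ij}(-u)H_{a+1;kl}(u),\qquad
C^{r,s}_{a;il}=[B^{(r)}_{a;1l},B^{(s)}_{a+1;i1}].
\]
The following relations are modelled on \cite[Thm.~4.1]{LPTTW}. When we say that two matrices commute, we refer to all coefficients of all their entries.
\begin{enumerate}
\item[(R1)] Each $H_a$ is a reflection matrix, and $H_a$ commutes with $H_c$ for $c\ne a$.
\item[(R2)] $Z_{a;ij,kl}(u)+2uZ_{a;ji,kl}(u)=Z_{a;ij,kl}(-u)+2uZ_{a;ij,lk}(-u)$.
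\item[(R3)] The rows of $B_a$ are $K_a$-vectors, its columns are $H_{a+1}$-vectors, and $B_a$ commutes with $H_c$ for $c\ne a,a+1$.
\item[(R4)] $B_a$ commutes with $B_c$ for $|a-c|>1$, and
\[
[B_{a;ij}(u),B_{a;kl}(v)]=Z^-_{a;jl,ki}[-u,v]-(u-v)\,B_{a;kj}[u,v]\,B_{a;il}[u,v].
\]
\item[(R5)] $[B^{(r)}_{a;kl},B^{(s)}_{a+1;ij}]=\delta_{jk}C^{r,s}_{a;il}$, and as matrices
\[
C_a^{r,s+1}-C_a^{r+1,s}-\tfrac{\mu_{a+1}}2\,C_a^{r,s}=B_{a+1}^{(s)}B_a^{(r)}.
\]
\item[(R6)] If $1<a<n$ and $\mu_a=1$, then
\[
\big[[b(w),X_i^{(1)}],X_k^{(1)}\big]+\big[[b(w),X_k^{(1)}],X_i^{(1)}\big]=\Res_v\big(Y_{ik}(v)+Y_{ki}(v)\big)\,b[v-\tfrac12,w]
\]
for both of the following choices of $\big(b,\,X_i,\,Y_{ik}(v)\big)$:
\[
\big(B_{a-1;1l},\ B_{a;i1},\ Z_{a;11,ik}(v)\big),\qquad \big(B_{a;l1},\ B_{a-1;1i},\ Z_{a-1;ik,11}(-v)\big).
\]
\end{enumerate}

\begin{dfn}\label{def:Y}
Fix the data of \S\ref{ss:data}. The \emph{shifted twisted Yangian of mixed type} $\tY_\la$ is the algebra generated by the entries of the matrices $H_a^{(r)}$ and $B_a^{(r)}$ in \eqref{gens}, subject to (R1)--(R6) and the symmetry relation
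\begin{equation}\label{R0}
H_1^\sharp(u)=(1-2\eps u)H_1(u).
\end{equation}
Its \emph{truncation} $\Y_\la$ is the quotient by the relation $H_1^-(u)=0$, together with
\begin{equation}\label{extra}
\Res_u B_1(u+\tfrac12)H_1(u)=0\qquad\text{if $n>1$, $\mu_1=1$ and $p_1$ is even.}
\end{equation}
\end{dfn}

\subsection{Gauss components satisfy the relations}
Let $S$ be a reflection matrix whose indices are divided into blocks $I_1,\dots,I_n$ of sizes $\mu_1,\dots,\mu_n$. In this subsection $m_a=\mu_1+\dots+\mu_a$ and $I_{\lle a}=I_1\cup\dots\cup I_a$. Assume that the principal submatrix of $S$ on each $I_{\lle a}$ is invertible. Then $S=FDE$, with $F$ block lower unitriangular, $E$ block upper unitriangular, and $D=\operatorname{diag}(D_1,\dots,D_n)$. Part (2) below is a block version of the shift homomorphisms of \cite{LWW25}.

\begin{prop}\label{prop:rel}\
\begin{enumerate}
\item The matrices $H_a(u)=D_a(u-\frac{m_{a-1}}2)$ and $B_a(u)=F_{a+1,a}(u-\frac{m_a}2)^-$ satisfy {\rm(R1)--(R6)}.
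\item Let $s_a\gge0$ be integers, and let $\phi_a\in\bC((u^{-1}))^\times$ satisfy $\phi_{a+1}(u)=u^{2s_a}\phi_a(u-\frac{\mu_a}2)$. Then $\phi_aH_a$ and $(\sqrt{-1})^{s_a}(u^{s_a}B_a)^-$ also satisfy {\rm(R1)--(R6)}.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Apply \S\ref{ss:two} with $I=I_{\lle a}$. Then $K_a$ is the last diagonal block of $\bK$, $H_{a+1}$ is the first diagonal block of $\bH$, and $B_a$ is the $(I_{a+1},I_a)$ block of $\bB^-$. The matrices $H_c,B_{c-1}$ for $c\lle a$ are built from $\bK$, and the matrices $H_c,B_c$ for $c>a$ are built from $\bH$. So Proposition~\ref{prop:two} gives (R1), (R2), (R3) and the first half of (R4).

For the second half, keep the terms of Proposition~\ref{prop:two}(4) that have negative exponents in both $u$ and $v$. If $x$ is regular and $x'$ is arbitrary, then $x[u,v](x'(u)-x'(v))$ has no such terms, and nor does the product in the other order. Thus only $\bB^-$ contributes to the quadratic term, and (R4) follows from \eqref{dd}.

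Next apply Lemma~\ref{lem:three} to the reflection matrix $\bH$, split after its first block, and to a column of $\bB$ indexed by $I_a$. As $a$ varies, this gives (R5) and, by polarization, the first case of (R6). The second case is the first case for the reflection matrix $\tS(-u-\frac{m_n}2)$ with its blocks in the opposite order. Indeed, $\tS=E^{-1}D^{-1}F^{-1}$, so by Proposition~\ref{prop:two}(2) this passage interchanges $H_a$ with $K_a$ and replaces $B_a$ by $-B_a^t$.

(2) The change multiplies $Z_a$ by $u^{2s_a}$ and replaces $B_a^{(r)}$ by $(\sqrt{-1})^{s_a}B_a^{(r+s_a)}$. It preserves (R1), (R2) and (R5), and also (R3) by \eqref{dd}. In coefficients, (R4) is
\begin{equation}\label{R4c}
[B^{(r)}_{a;ij},B^{(s)}_{a;kl}]=(-1)^{r-1}\Res_u u^{r+s-2}Z_{a;jl,ki}(u)+\Big(\sum_{t=1}^{r-1}-\sum_{t=1}^{s-1}\Big)B_{a;kj}^{(t)}B_{a;il}^{(r+s-1-t)},
\end{equation}
which is preserved as well. For (R6), use Lemma~\ref{lem:three}(2) with $r=s_a+1$ in the first case and $r=s_{a-1}+1$ in the second.
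\end{proof}

\subsection{A spanning set}
The \emph{loop filtration} on $\tY_\la$ and on $\Y_\la$ is defined by giving $H_a^{(r)}$ degree $2r-2$ and $B_a^{(r)}$ degree $2r-2+d_a$. We write $\gr$ for the associated graded algebra, and $\sfh_a^{(r)}$, $\sfb_a^{(r)}$, $\sfb_{c,a}^{(r)}$ for the images of the generators and root vectors. The last of these has degree $2r-2+p_c-p_a$. The auxiliary filtration in Step~3 below is the one used in \cite[\S2.2]{LWW25}.

\begin{prop}\label{prop:span}
The algebra $\gr\tY_\la$ is spanned by the ordered monomials in the images of the elements \eqref{pbw}. For $\gr\Y_\la$, those with $r\lle p_a$ suffice.
\end{prop}

\begin{proof}
Let $\fh$ be the span of $1$ and the entries of all $\sfh_a^{(r)}$. Let $\fb_a$ be the span of the entries of the $\sfb_a^{(r)}$, and let $\fL$ be the Lie algebra generated by these spaces. It is enough to show that $\fL$ is spanned by $1$ and the stated elements.

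\emph{Step 1: the graded relations.} Write $Z_a(u)=\sum_{t\gge0}Z_a^{(t)}u^{d_a-t}$. Then $Z_a^{(0)}=G_a^{-1}\otimes G_{a+1}$. For $t\gge1$ the element $Z_a^{(t)}$ has degree at most $2t-2$, with image
\begin{equation}\label{z}
\sfz_a^{(t)}\equiv G_a^{-1}\otimes\sfh_{a+1}^{(t)}-G_a^{-1}\sfh_a^{(t)}G_a^{-1}\otimes G_{a+1}.
\end{equation}
In this proof $\equiv$ means equality modulo scalars. For $t>1$ it is an equality, since scalars have degree $0$.

By \eqref{RE}, a commutator of entries of $H_a^{(r)}$ and $H_a^{(s)}$ is a combination of products of entries of $H_a^{(t)}$ and $H_a^{(t')}$ with $t+t'<r+s$, where $H_a^{(0)}=G_a$. Only terms with $tt'=0$ survive in $\gr$, so $[\fh,\fh]\subseteq\fh$. Likewise, products of two or more generators drop out of the right sides of (R3)--(R6). From (R3) we get $[\fh,\fb_a]\subseteq\fb_a$, and in particular
\begin{equation}\label{hb}
\big[(G_a^{-1}\sfh_a^{(t)}G_a^{-1})_{ij},\sfb^{(s)}_{a;lk}\big]=-(G_a^{-1})_{ik}\,\sfb_{a;lj}^{(s+t-1)}-(-1)^t(G_a^{-1})_{kj}\,\sfb_{a;li}^{(s+t-1)}.
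\end{equation}
From \eqref{R4c}, (R5) and (R6) we get
\begin{gather}
[\sfb^{(r)}_{a;ij},\sfb^{(s)}_{a;kl}]=(-1)^{r-1}\sfz_{a;jl,ki}^{(r+s-1+d_a)},\label{bb}\\
[\sfb^{(s)}_{a+1;ij},\sfb^{(r)}_{a;kl}]=\delta_{jk}\,\sfb^{(r+s-1)}_{a+2,a;il},\label{bb2}\\
\big[[\sfb^{(r)},\sfx_i^{(1)}],\sfx_k^{(1)}\big]+\big[[\sfb^{(r)},\sfx_k^{(1)}],\sfx_i^{(1)}\big]=-(Y^0_{ik}+Y^0_{ki})\,\sfb^{(r+d)}.\label{serre}
\end{gather}
In \eqref{serre}, $\sfb^{(r)}$ and $\sfx_i^{(r)}$ are the images of the coefficients of $b$ and $X_i$, and $Y^0v^d$ is the leading term of the matrix $Y(v)$.

\emph{Step 2: the diagonal generators.} We claim that $(\sfh_a^{(r)})^t\equiv(-1)^r\eps_a\sfh_a^{(r)}$. For $a=1$ this follows from \eqref{R0}. By (R2) we have $\sfz^{(r)}_{a;ji,kl}\equiv(-1)^{d_a-r}\sfz^{(r)}_{a;ij,lk}$. If the claim holds for $a$, then the second term in \eqref{z} satisfies this identity. So the first term does too, which is the claim for $a+1$. Hence $\fh$ is spanned by $1$ and the images of the $H$-generators in \eqref{pbw}.

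\emph{Step 3: the root vectors.} Let $\fL_k$ be the sum of $\fh$ and the span of the Lie monomials of length at most $k$ in elements of $\sum_a\fb_a$. This is an exhaustive Lie algebra filtration of $\fL$. In this step we work in $\bigoplus_{k\gge1}\fL_k/\fL_{k-1}$, which is generated by the images of the $\fb_a$. There $[\fb_a,\fb_c]=0$ unless $|a-c|=1$, by (R4) and \eqref{bb}. We claim that also
\begin{equation}\label{ser0}
[\fb_a,[\fb_a,\fb_{a-1}]]=0=[\fb_{a-1},[\fb_{a-1},\fb_a]].
\end{equation}

Suppose that $\mu_a>1$. By \eqref{bb2}, the inner bracket of $[\sfb_{a;kl}^{(t)},[\sfb_{a;ij}^{(s)},\sfb_{a-1;jq}^{(r)}]]$ does not depend on $j$. Choosing $j\ne l$ shows that the expression vanishes. The second identity is proved in the same way.

Suppose that $\mu_a=1$. By \eqref{bb2}, the element $[[\sfb^{(r)},\sfx_i^{(s)}],\sfx_k^{(t)}]$ depends on $r,s$ only through $r+s$. It is also unchanged when $(i,s)$ and $(k,t)$ are exchanged. So it equals $[[\sfb^{(r+s+t-2)},\sfx_i^{(1)}],\sfx_k^{(1)}]$ and is symmetric in $i,k$. By \eqref{serre} it vanishes. This proves \eqref{ser0}.

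For $a\lle c$ let $\fb_{[a,c]}=[\fb_c,[\dots,[\fb_{a+1},\fb_a]\dots]]$. Non-adjacent factors commute, so the brackets may be placed arbitrarily. By \eqref{bb2}, this space is spanned by the entries of the $\sfb^{(r)}_{c+1,a}$. It remains to see that $\sum\fb_{[a,c]}$ is stable under each $\ad\fb_k$. This is clear unless $a\lle k\lle c$, and in that case we show that $[\fb_k,\fb_{[a,c]}]=0$.

Bracket the factors with indices $k-1,k,k+1$ first. By \eqref{ser0}, we only need to consider
\[
[y,[x,[y',z]]]=[[y,x],[y',z]]
\]
for generators $x\in\fb_{k+1}$, $y,y'\in\fb_k$ and $z\in\fb_{k-1}$. Let $i$ be the row index of $y'$ and $j$ the column index of $y$. By \eqref{bb2}, after changing $x$ and $z$ we may assume that $y=y'=\sfb^{(1)}_{k;ij}$. Then $2[[y,x],[y,z]]=(\ad y)^2[x,z]=0$. This proves the statement for $\tY_\la$.

\emph{Step 4: truncation.} We show by induction on $a$ that $\sfh_a^{(r)}=0$ and $\sfb_a^{(r)}=0$ in $\gr\Y_\la$ for $r>p_a$. The same then holds for $\sfb^{(r)}_{c,a}$, by its definition. The statement for $\sfh_1$ is a defining relation. If the statements for $\sfh_a$ and $\sfb_a$ hold, then \eqref{bb} with $s=1$ gives $\sfz_a^{(t)}=0$ for $t>p_{a+1}$, and \eqref{z} gives the statement for $\sfh_{a+1}$.

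It remains to deduce the statement for $\sfb_a$ from those for $\sfh_a$ and $\sfb_{a-1}$. The right side of \eqref{hb} vanishes for $t>p_a$. If $\mu_a>1$, we take $s=1$ and $i\ne j$, and conclude because distinct rows of $G_a^{-1}$ are linearly independent. If $\mu_a=1$, we get $\sfb_a^{(r)}=0$ whenever $r\gge t>p_a$ for some even $t$.

The only element left is $\sfb_a^{(p_a+1)}$ with $\mu_a=1$ and $p_a$ even. For $a=1$ it vanishes by \eqref{extra}. For $a>1$ put $d=d_{a-1}$, $r=p_{a-1}+1$, $\sfb=\sfb_{a;l1}$ and $\sfx_i=\sfb_{a-1;1i}$, so that $r+d=p_a+1$. By \eqref{bb2} and induction,
\[
[\sfb^{(r)},\sfx_i^{(1)}]=[\sfb^{(1)},\sfx_i^{(r)}]=0.
\]
If $d$ is even, then $\eps_{a-1}=\eps_a=1$. Hence $Y^0$ in \eqref{serre} is symmetric and nonzero, and $\sfb^{(r+d)}=0$. If $d$ is odd, note that $\sfb^{(r)}$ commutes with $[\sfx_i^{(1)},\sfx_k^{(1)}]=\sfz^{(d+1)}_{a-1;ik,11}$. It also commutes with $\sfh_{a-1}^{(d+1)}$, and hence with $\sfh_a^{(d+1)}$ by \eqref{z}. Since $d+1$ is even, \eqref{hb} gives $\sfb^{(r+d)}=0$ again.
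\end{proof}

\section{Generators for finite $W$-algebras}\label{sec:W}

In this section we show that the formulas \eqref{Phi} make sense and define a homomorphism.

\subsection{Finite $W$-algebras}\label{ss:W}
Identify $\g$ with $\g^*$ by the form $\frac12\tr(xy)$, and let $\chi$ correspond to $e$. Let $\g(j)$ be the $j$-eigenspace of $\ad h$. Put $\fm=\bigoplus_{j\lle-2}\g(j)$ and $\fn=\bigoplus_{j<0}\g(j)$. Let $Q$ be the quotient of $\rU(\g)$ by the left ideal generated by the elements $x-\chi(x)$ with $x\in\fm$, and let $\bar1\in Q$ be the class of $1$. Then
\[
W=\rU(\g,e)=Q^{\ad\fn},\qquad\text{with product } (x\bar1)(y\bar1)=xy\bar1.
\]
The Kazhdan filtration $\mathrm F_\bullet W$ is induced by giving $\g(j)$ degree $j+2$. We use the following two facts.
\begin{enumerate}
\item[(W1)] Restriction of symbols identifies the Kazhdan associated graded algebra of $W$ with $\bC[\cS]$, where $\cS=e+\g^f$. Also $[\mathrm F_iW,\mathrm F_jW]\subseteq\mathrm F_{i+j-2}W$. As a filtered algebra, $W$ agrees with the version defined by a Lagrangian subspace of $\g(-1)$. See \cite[Thm.~4.1]{GG02}.
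\item[(W2)] View a homogeneous basis of $\g^e$ as linear coordinates on $\cS$. Its elements $x\in\g^e(j)$ have lifts $\Theta(x)\in\mathrm F_{j+2}W$ whose ordered monomials form a basis of $W$. Giving $\Theta(x)$ degree $j$ defines an algebra filtration, the \emph{loop filtration}, with $\gr W=\rU(\g^e)$. See \cite[Thm.~4.6]{Pr02} and \cite[Thms.~3.6 and~3.8]{BGK08}.
\end{enumerate}
A monomial with $k$ factors has Kazhdan degree equal to its loop degree plus $2k$. This gives a third fact.
\begin{enumerate}
\item[(W3)] For $j\gge0$, an element of $\mathrm F_{j+2}W$ has loop degree at most $j$. Its image in $\gr_jW$ is, modulo scalars, the element of $\g^e=(\g^f)^*$ given by the differential at $e$ of its Kazhdan symbol.
\end{enumerate}

\subsection{A completion of $\rU(\g)$}
The following ring takes the place of the localized Rees algebra of \cite{DKV18}. Fix an ordered homogeneous basis of $\g$ that ends with a basis of $\fm$. The ordered monomials in the elements $x-\chi(x)$, for $x$ in this basis, form a basis of $\rU(\g)$. For $x\in\g(j)$, give $x-\chi(x)$ \emph{degree} $j+2$ and \emph{weight} $j+\frac32$. If $x\in\g(i)$ and $y\in\g(j)$, then $[x,y]$ has degree and weight at most $i+j+2$. So both notions define algebra filtrations with commutative associated graded algebras.

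Let $\hU$ be the completion with respect to weight. A monomial that contains a factor from $\fm$ kills $\bar1$. All other monomials, except $1$, have positive degree and weight. Hence $\hU$ acts on $Q$, and elements of negative weight kill $\bar1$. Approximating by elements of $\rU(\g)$, we see that
\[
\cN=\{x\in\hU\mid x\bar1\in W\}=\{x\in\hU\mid[\xi,x]\bar1=0\text{ for all }\xi\in\fn\}
\]
is a closed subalgebra, and that $x\mapsto x\bar1$ is a homomorphism $\cN\to W$. It kills the elements of negative weight, so it extends to $\cN\{u,v,\dots\}\to W\{u,v,\dots\}$.

Let $\cJ\subset\hU\{u,v,\dots\}$ consist of the series all of whose coefficients kill $\bar1$. This is a left ideal, stable under substitutions and divided differences. We give $u$ degree $2$, and say that a series has degree at most $d$ if all its monomials do. This notion is multiplicative, and
\begin{equation}\label{neg}
\text{a regular series of negative degree lies in }\cJ.
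\end{equation}

The \emph{symbol} of a series $x$ of degree at most $d$ is the sum of its monomials of degree $d$. We regard it as a formal function on $\g$ at $e$ with values in $\bC[u^{\pm1}]$. Symbols are multiplicative and are not affected by shifts of $u$. For elements of $\cN$, they restrict on $\cS$ to Kazhdan symbols. We write $x|_e$ for the value of the symbol at $e$. Note that $x-x|_e$ has weight at most $d-\frac12$.

\subsection{The Gauss decomposition of the evaluation matrix}
Let $V_a\subseteq V$ be the sum of the irreducible $\mathfrak{sl}_2$-submodules of dimension $p_a$. These spaces are mutually orthogonal. Choose a basis $\{v_i\}$ of $h$-eigenvectors of $V$, indexed by $I_0\sqcup\dots\sqcup I_n$, such that $I_0$ gives a basis of $fV$ and $I_a$ gives a basis of $V_a\cap\ker e$. Write $|i|$ for the $h$-eigenvalue of $v_i$, and put $I_{\lle a}=I_0\cup\dots\cup I_a$ and $m_a=|I_{\lle a}|$.

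Define $v^i$ by $\langle v^i,v_j\rangle=\delta_{ij}$. For $a\gge1$, the vectors $v^i$ with $i\in I_a$ form a basis of $V_a\cap\ker f$. On this space the form $\langle x,e^{p_a-1}y\rangle$ is nondegenerate and $\eps_a$-symmetric. So we can choose the basis in such a way that
\[
\eps\langle v^i,e^{p_a-1}v^j\rangle=(G_a^{-1})_{ij}\qquad(i,j\in I_a).
\]

For $x,y\in V$ let $x\circ y\in\g$ be the map $z\mapsto\langle z,y\rangle x-\langle x,z\rangle y$, and put
\begin{equation}\label{A}
A_{ij}(u)=(u+\tfrac\eps2)\langle v_i,v_j\rangle+v_i\circ v_j.
\end{equation}
Then $A$ is a reflection matrix. This is the evaluation homomorphism of \cite[\S2.15]{Mol07}, and it can be checked directly from $y\circ x=-\eps\,x\circ y$ and $[\xi,x\circ y]=\xi x\circ y+x\circ\xi y$. The last identity also shows that, for $\xi\in\g$ with $\xi v_j=\sum_i\xi_{ij}v_i$,
\begin{equation}\label{cov}
[\xi,A_{ij}]=\sum_l(\xi_{li}A_{lj}+A_{il}\xi_{lj}).
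\end{equation}
The entry $A_{ij}$ has degree at most $|i|+|j|+2$, and its symbol is the function $x\mapsto\langle v_i,(u-x)v_j\rangle$. The inverse of this matrix of symbols is
\begin{equation}\label{T}
T_{ij}(x)=\eps\langle v^i,(u-x)^{-1}v^j\rangle.
\end{equation}
We write $A_{00}$ for the principal submatrix of $A$ on $I_0$.

\begin{lem}\label{lem:inv}
For $I=I_{\lle a}$ with $0\lle a\lle n$, the matrix $A_{II}$ is invertible over $\hU\{u\}$, and the $(i,j)$ entry of its inverse has degree at most $-|i|-|j|-2$. The entries of $A_{00}^{-1}$ are regular. The Schur complement of $A_{00}$ in $A$ has value $\operatorname{diag}(u^{p_1}G_1,\dots,u^{p_n}G_n)$ at $e$.
\end{lem}

\begin{proof}
The form $\langle x,ey\rangle$ is nondegenerate on $fV$. Indeed, $(fV)^\perp=\ker f$ meets $eV$ trivially, and $e$ is injective on $fV$. So $\det A_{00}|_e$ does not vanish at $u=0$. It is a monomial in $u$ by homogeneity, and hence a nonzero constant.

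The inverse of the Schur complement at $e$ is the lower corner of $T(e)$. By \eqref{T} this corner is $\operatorname{diag}(u^{-p_a}G_a^{-1})$. Thus each $L=A_{II}|_e$ is invertible over $\bC[u^{\pm1}]$, and over $\bC[u]$ if $a=0$. The $(i,j)$ entry of $(1-L^{-1}A_{II})^k$ has degree at most $|j|-|i|$ and weight at most $|j|-|i|-\frac k2$. So $\sum_{k\gge0}(1-L^{-1}A_{II})^kL^{-1}$ converges to an inverse with the stated properties.
\end{proof}

We may now form the Gauss decomposition $A=FDE$ for the blocks $I_0,\dots,I_n$. Put
\[
\widehat H_a(u)=D_a(u-\tfrac{m_{a-1}}2),\qquad \widehat B_a(u)=F_{a+1,a}(u-\tfrac{m_a}2)^-\qquad(a\gge1).
\]
By Lemma~\ref{lem:inv}, these have degree at most $2p_a$ and $d_a$ respectively, and $\widehat H_a|_e=u^{p_a}G_a$.

\subsection{Invariance}

\begin{prop}\label{prop:invariant}
All coefficients of the entries of $\widehat H_a$ and $\widehat B_a$ lie in $\cN$.
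\end{prop}

\begin{proof}
Fix $a\gge1$. In this proof we use the two-block notation of \S\ref{ss:two} for $S=A$ and $I=I_{\lle a}$; the set $J$ is empty if $a=n$. Call $p\in I$ \emph{high} if $|p|>p_a-1$. High indices lie in $I_0$.

\emph{Step 1.} Put $F^0=A_{\bullet I_0}A_{00}^{-1}$. Its entry $F^0_{qp}$ is regular of degree at most $|q|-|p|$. By \eqref{neg} it lies in $\cJ$ if $|q|<|p|$. Hence, for high $p$ and any row vector $y$ of series indexed by $I$,
\[
\big(yA_{II_0}A_{00}^{-1}\big)_p=y_p+\sum_{q\in I\setminus I_0}y_qF^0_{qp}\equiv y_p\pmod{\cJ}.
\]
Take $y$ to be row $i\in I_a$ of $\tD$. The left side vanishes, so $\bK_{ip}\in\cJ$. By Lemma~\ref{lem:basic}(2), $2u\bK_{pi}(-u)=c(u)\bK_{ip}(u)-\bK_{ip}(-u)$ lies in $\cJ$ too. Next take $y$ to be row $l\in J$ of $F$. The left side is then $F^0_{lp}$. Thus, for high $p$, $i\in I_a$ and $l\in J$,
\begin{equation}\label{high}
\tD_{ip},\ \tD_{pi}\in\cJ,\qquad F_{lp}^-\in\cJ,\qquad F_{lp}\in\cJ\ \text{ if }|l|<|p|.
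\end{equation}

\emph{Step 2.} Let $\xi\in\fn$ and $\delta=\ad\xi$. If $\xi_{lp}\ne0$ then $|l|<|p|$. Therefore every index $p$ that contributes to the sums below is high. For $i,j\in I_a$, \eqref{cov} gives
\[
\delta\tD_{ij}=-\sum_{p\in I}\tD_{ip}\Big(\xi_{jp}+\sum_{l\in J}\xi_{lp}F_{lj}\Big)-\sum_{p\in I}\Big(\xi_{ip}+\sum_{l\in J}E_{il}\xi_{lp}\Big)\tD_{pj}.
\]
By \eqref{high}, all terms lie in $\cJ$, except possibly the products $\tD_{ip}F_{lj}$ with $|l|<|p|$. For these, Proposition~\ref{prop:two}(3) and \eqref{high} give
\[
\bK_{ip}(u)\bB_{lj}(v)=\bB_{lj}(v)\bK_{ip}(u)-\bK_{ij}(u)\bB_{lp}[-u,v]-\bB_{li}[u,v]\bK_{jp}(u)\in\cJ.
\]
Setting $v=-u$ shows that $\tD_{ip}F_{lj}\in\cJ$. So the last diagonal block of $\tD$, which is $D_a^{-1}$, has entries in $\cN\{u\}$. Its part of top weight is the scalar matrix $u^{-p_a}G_a^{-1}$. Its inverse is therefore a convergent geometric series over $\cN\{u\}$. This proves the claim for $\widehat H_a$.

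\emph{Step 3.} Let $k\in I_{a+1}$ and $j\in I_a$. For $l\in J$ we have $|l|\gge|k|$, so $\xi_{lk}=0$. By \eqref{der} and \eqref{cov},
\[
\delta F_{kj}=\xi_{jk}-\sum_{p\in I}\xi_{jp}F_{kp}-\sum_{l\in J,\,p\in I}\xi_{lp}F_{kp}F_{lj}+\sum_{l\in J,\,p\in I}\xi_{lp}D'_{kl}\tD_{pj}.
\]
By \eqref{high}, the first two terms are regular modulo $\cJ$, and the last lies in $\cJ$. In the third term we have $|p|>|l|\gge|k|$, so $F_{kp}\in\cJ$. Proposition~\ref{prop:two}(4) at $v=u$ gives
\[
\bB_{kp}(u)\bB_{lj}(u)=\bB_{lj}(u)\bB_{kp}(u)+\bfZ_{pj,lk}[-u,u].
\]
This lies in $\cJ$, because $\bfZ_{pj,lk}(u)=\bH_{lk}(u)\bK_{pj}(-u)$ does. Hence $\delta F_{kj}^-\in\cJ$, which is the claim for $\widehat B_a$.
\end{proof}

\subsection{The homomorphism}

\begin{prop}\label{prop:hom}
The formulas \eqref{Phi} define a homomorphism $\Phi:\Y_\la\to W$. It sends the entries of $H_a^{(r)}$ into $\mathrm F_{2r}W$, and those of $B^{(r)}_{c,a}$ into $\mathrm F_{2r+p_c-p_a}W$.
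\end{prop}

\begin{proof}
The coefficient of $u^{p_a-r}$ in $\widehat H_a$ has degree at most $2r$. Applied to $\bar1$, it gives $0$ if $r<0$ and $G_a$ if $r=0$. So $\widehat H_a\bar1$ has the shape \eqref{gens}. The coefficient of $u^{-r}$ in $\widehat B_a$ has degree at most $2r+d_a$, and the bound for root vectors follows from (W1).

By Proposition~\ref{prop:rel}(1), applied to all the blocks $I_0,\dots,I_n$, the relations (R1)--(R6) hold over $\hU$. By Proposition~\ref{prop:invariant}, those with block indices at least $1$ hold over $\cN$, and hence over $W$.

We next prove \eqref{R0}. If $e=0$, then $I_0$ is empty, $\widehat H_1=A$, and the relation is immediate from \eqref{A}. Otherwise let $K(u)=A_{00}(-u-\frac{m_0}2)^{-1}$, and let $\omega$ be the inverse of the matrix $(-\langle v_i,ev_j\rangle)_{i,j\in I_0}$. Then $\omega^t=-\eps\omega$. Choose $i,j$ with $\omega_{ij}\ne0$, so that $|i|+|j|=-2$. The series $K_{ij}$ and $K_{ji}$ are regular of degree at most $0$. Modulo $\cJ$ they therefore equal their values at $e$, which are $\omega_{ij}$ and $-\eps\omega_{ij}$. By Proposition~\ref{prop:two}(1),(5),
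\[
\widehat H_1^\sharp(u)K_{ij}(u)=\widehat H_1(u)K^\sharp_{ij}(u).
\]
Applying this to $\bar1$ and dividing by $\omega_{ij}$ gives \eqref{R0}.

Finally, the Schur complement of $A_{00}$ in $A$ is regular by Lemma~\ref{lem:inv}. Its first block column contains $D_1$ and $F_{21}D_1$. So $D_1$ and $F_{21}^-D_1$ are regular. After a shift of $u$, this says that $\widehat H_1(u)$ and $\widehat B_1(u+\frac{\mu_1}2)\widehat H_1(u)$ are regular. Both truncation relations follow.
\end{proof}

\section{The isomorphism theorem}\label{sec:iso}

In this section we compute the leading terms of the images of the generators, and deduce Theorems~\ref{thmA} and~\ref{thmB}.

\subsection{Leading terms}
Write $\xi^*$ for the adjoint of $\xi\in\operatorname{End}V$. For $a\lle c$ put
\[
\g^e_{c,a}=\{\xi-\xi^*\mid\xi\in\Hom_{\bC[e]}(V_c,V_a)\},\qquad\text{so that}\quad\g^e=\bigoplus_{a\lle c}\g^e_{c,a}.
\]
Since $V_a\cong(\bC[z]/z^{p_a})^{\mu_a}$ and $e^*=-e$, we have
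\begin{equation}\label{dim}
\dim\g^e_{c,a}=p_a\mu_a\mu_c\quad(a<c),\qquad \dim\g^e_{a,a}=\sum_{r=1}^{p_a}\tfrac12\mu_a\big(\mu_a+(-1)^r\eps_a\big).
\end{equation}
Thus $\dim\g^e$ is the number of elements \eqref{pbw} with $r\lle p_a$.

For $a<c<n$, the space $\Hom_{\bC[e]}(V_{c+1},V_a)$ is spanned by maps that factor through $V_c$, because $p_a<p_c<p_{c+1}$. Hence $[\g^e_{c,a},\g^e_{c+1,c}]=\g^e_{c+1,a}$, and $\g^e$ is generated by the spaces $\g^e_{a,a}$ and $\g^e_{a+1,a}$.

By Proposition~\ref{prop:hom} and (W3), $\Phi$ respects the loop filtrations, and $\gr\Phi$ sends the entries of $\sfh_a^{(r)}$ and $\sfb_a^{(r)}$ into $\bC\oplus\g^e$.

\begin{lem}\label{lem:lead}
Modulo scalars, the images under $\gr\Phi$ of the entries of the $\sfh_a^{(r)}$ span $\g^e_{a,a}$, and those of the $\sfb_a^{(r)}$ span $\g^e_{a+1,a}$.
\end{lem}

\begin{proof}
By (W3) we must compute differentials at $e$ of symbols. At the level of symbols we have $T=E^{-1}D^{-1}F^{-1}$. By Lemma~\ref{lem:inv}, $E_{a,c}$ and $F_{c,a}$ vanish at $e$ for $1\lle a<c$. The differentials of the blocks of $T$ at $e$ are therefore
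\[
dT_{a,a}=-u^{-2p_a}G_a^{-1}(dD_a)G_a^{-1},\qquad dT_{a+1,a}=-u^{-p_{a+1}}G_{a+1}^{-1}\,dF_{a+1,a}.
\]
So for $c=a$ and $c=a+1$ we need the span of the coefficients of $u^{-p_c-r}$ in $dT_{ij}$, where $r\gge1$, $i\in I_c$ and $j\in I_a$. By \eqref{T}, this coefficient is the linear form $y\mapsto\eps\tr(y\,\xi^r_{ij})$, where
\[
\xi_{ij}^r(x)=\sum_{s+t=p_c+r-2}\langle v^i,e^sx\rangle\,e^tv^j.
\]
The map $\xi^r_{ij}$ kills $V_b$ for $b\ne c$. It commutes with $e$, because $e^{p_c+r-1}$ kills both $v^i$ and $v^j$. For $l\in I_c$ it sends $v^l$ to $\eps(G_c^{-1})_{il}\,e^{r-1}v^j$. Hence the maps $\xi^r_{ij}$ span $\Hom_{\bC[e]}(V_c,V_a)$. Since $\tr(y\xi)=\frac12\tr\big(y(\xi-\xi^*)\big)$ for $y\in\g$, the lemma follows.
\end{proof}

\subsection{Proof of the main theorems}

\begin{thm}\label{thm:iso}
The map $\Phi:\Y_\la\to\rU(\g,e)$ is an isomorphism, and it induces $\gr\Y_\la\cong\rU(\g^e)$. The ordered monomials in the elements \eqref{pbw} with $r\lle p_a$ form a basis of $\Y_\la$. If $H_a^{(r)}$ is given degree $2r$ and $B_{c,a}^{(r)}$ degree $2r+p_c-p_a$, then the monomials of degree at most $d$ map to a basis of $\mathrm F_dW$.
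\end{thm}

\begin{proof}
Let $\fL\subset\gr\Y_\la$ be the Lie algebra from the proof of Proposition~\ref{prop:span}. By Lemma~\ref{lem:lead}, $\gr\Phi$ maps $\fL$ onto $\bC\oplus\g^e$. We showed that $\fL$ is spanned by $1$ and the images of the PBW generators with $r\lle p_a$. By \eqref{dim} there are $\dim\g^e$ of these, so they map to a basis of $\g^e$ modulo scalars.

Consequently $\gr\Phi$ takes the spanning set of Proposition~\ref{prop:span} to a basis of $\rU(\g^e)$. So that set is a basis and $\gr\Phi$ is bijective. The loop filtrations are nonnegative and exhaustive, so $\Phi$ is bijective and the ordered monomials form a basis of $\Y_\la$.

By (W3), the Kazhdan symbols of the images of these generators have differentials at $e$ that form a basis of $\g^e$. The symbols are homogeneous, so they freely generate the positively graded algebra $\bC[\cS]$. This proves the last statement.
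\end{proof}

\begin{cor}\label{cor:pbw}
The ordered monomials in the elements \eqref{pbw} form a basis of $\tY_\la$.
\end{cor}

\begin{proof}
They span by Proposition~\ref{prop:span}. Let $\la'$ be obtained by adding $2k$ to every part of $\la$. The assignment
\[
H_a(u)\mapsto\big(u-\tfrac12(\mu_1+\dots+\mu_{a-1})\big)^{-2k}H_a(u),\qquad B_a(u)\mapsto B_a(u)
\]
fixes each $Z_a$ and preserves \eqref{R0}. It therefore defines a filtered homomorphism $\tY_\la\to\Y_{\la'}$. On associated graded algebras it sends each PBW generator to the generator of the same name, up to adding a scalar. Given finitely many monomials, take $k$ large and apply Theorem~\ref{thm:iso} to $\la'$. This shows that they are linearly independent.
\end{proof}

\section{Even nilpotent elements and Pfaffian generators}\label{sec:even}

In this section all $d_a$ are even. We identify $\Y_\la$ with the algebra of \cite{LPTTW} and prove Theorem~\ref{thmC}.

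\subsection{Comparison with types AI and AII}
Put $N=\sum\mu_a$, $\ell=p_n$ and $s_a=d_a/2$, and let $\pm$ be the common sign of the $\eps_a$. Let $\Y_N^\pm$ be the twisted Yangian, with generating matrix $S(u)$ and form $G$ as in \cite[\S2.2]{LPTTW}. The matrix $G$ is block diagonal for $\mu=(\mu_1,\dots,\mu_n)$, and we take the $G_a$ to be its blocks. The defining relations of $\Y^\pm_N$ say that $S(u)G$ is a reflection matrix and that $(SG)^\sharp=(1\pm2u)SG$.

Write $\dot H_a(u)=1+\sum\dot H_a^{(r)}u^{-r}$ and $\dot B_a(u)$ for the parabolic generating series of shape $\mu$ in \cite{LPTTW}. The matrices attached to $SG$ by Proposition~\ref{prop:rel}(1) are $\dot H_aG_a$ and $\dot B_a$. Let $\sigma$ be the shift matrix of minimal admissible shape $\mu$ whose shifts between adjacent blocks are the $s_a$. We need the following from \cite{LPTTW}.
\begin{itemize}
\item By \cite[Thm.~B]{LPTTW}, $\Y_N^\pm(\sigma)$ is the subalgebra of $\Y_N^\pm$ generated by the entries of all $\dot H_a^{(r)}$ and of the $\dot B_a^{(r)}$ with $r>s_a$.
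\item By definition \cite[\S11.2 and \S11.4]{LPTTW}, $\Y^\pm_{N,\ell}(\sigma)$ is its quotient by the following relations. If $\ell$ is odd, $\dot H_1^{(r)}\pm\frac12\dot H_1^{(r-1)}=0$ for $r>p_1$. If $\ell$ is even, $\dot H_1^{(r)}=0$ for $r>p_1$; if moreover $\mu_1=1$ and $n>1$, the coefficient of $u^{-p_1-1}$ in $\mathring B_1(u+\frac12)\dot H_1(u)$ vanishes, where $\mathring B_1=(u^{s_1}\dot B_1)^-$.
\item The canonical filtration gives degree $r$ to $\dot H_a^{(r)}$ and to the root vectors $\dot B^{(r)}_{c,a}$.
\end{itemize}

\begin{thm}\label{thm:even}
There are isomorphisms $\tY_\la\cong\Y_N^\pm(\sigma)$ and $\Y_\la\cong\Y^\pm_{N,\ell}(\sigma)$. The resulting isomorphism $\Y^\pm_{N,\ell}(\sigma)\cong\rU(\g,e)$ takes the doubled canonical filtration to the Kazhdan filtration.
\end{thm}

\begin{proof}
If $\ell$ is even, then $\eps=\mp1$, and we put $\phi_1=u^{p_1}$. If $\ell$ is odd, then $\eps=\pm1$, and we put $\phi_1=u^{p_1-1}(u\pm\frac12)$. In both cases
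\[
(1\pm2u)\phi_1(-u)=(1-2\eps u)\phi_1(u).
\]
Define $\phi_{a+1}(u)=u^{d_a}\phi_a(u-\frac{\mu_a}2)$, which is monic of degree $p_{a+1}$. By Proposition~\ref{prop:rel}(2) and the last display, the formulas
\[
H_a\mapsto\phi_a\dot H_aG_a,\qquad B_a\mapsto(\sqrt{-1})^{s_a}(u^{s_a}\dot B_a)^-
\]
define a homomorphism $\tY_\la\to\Y_N^\pm$. Its image is $\Y_N^\pm(\sigma)$.

This map is filtered if the coefficient $S^{(r)}$ of $u^{-r}$ is given degree $2r-2$. In the associated graded algebras, it sends $\sfh_a^{(r)}$ to the $(a,a)$ block of $S^{(r)}G$, modulo scalars. It sends $\sfb^{(r)}_{c,a}$ to a nonzero multiple of the $(c,a)$ block of $S^{(r+s_a+\dots+s_{c-1})}$. The associated graded algebra of $\Y_N^\pm$ is the enveloping algebra of the twisted current algebra \cite[Ch.~2]{Mol07}, and the PBW generators go, modulo scalars, to linearly independent elements of that Lie algebra. By Proposition~\ref{prop:span} the map is injective.

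The truncation relations of Definition~\ref{def:Y} become exactly those recalled above. This gives the second isomorphism. Finally, by Proposition~\ref{prop:hom} the generators of canonical degree $r$ map into $\mathrm F_{2r}W$. Conversely, the basis of $\mathrm F_{2d}W$ in Theorem~\ref{thm:iso} comes from elements of canonical degree at most $d$. So the filtrations agree.
\end{proof}

\subsection{Pfaffian generators}
Let $\g=\mathfrak{so}_{2m}$. In \cite[Prop.~12.5]{LPTTW} central elements $z_k\in\Y^\pm_{N,\ell}(\sigma)$ are defined as follows: $z_k$ is the coefficient of $u^{2m-k}$ in the product of the Sklyanin determinant $\sdet S(u+\frac{N-1}2)$ with a certain scalar series of degree $2m$. A \emph{Pfaffian generator} is a central element $\Pf$ of canonical degree $m$ such that $z_2,z_4,\dots,z_{2m-2},\Pf$ are algebraically independent \cite[Def.~12.7]{LPTTW}.

\begin{thm}\label{thm:pf}
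Consider $\Y^+_{N,\ell}(\sigma)$ with $N$ even and $\ell$ odd, or $\Y^-_{N,\ell}(\sigma)$ with $\ell$ even. This algebra has a Pfaffian generator $\Pf$, and its center is freely generated by $z_2,z_4,\dots,z_{2m-2},\Pf$.
\end{thm}

\begin{proof}
Identify the algebra with $W$ by Theorem~\ref{thm:even}. When $u$ is given degree $2$, the $R$-matrices in the definition of $\sdet$ have symbol $1$. So the symbol of $\sdet S(u)$ is the ordinary determinant of the symbol of $S(u)$, which is the product of the determinants of the symbols of the $\dot H_a(u)$. As $\sum p_a\mu_a=2m$, the symbol of $\sum z_ku^{2m-k}$ is a nonzero multiple of the restriction to $\cS$ of
\[
\prod_{a=1}^n\det D_a=\frac{\det A}{\det A_{00}},
\]
where all matrices now stand for their symbols. The denominator is polynomial in $u$ and homogeneous of degree $0$, so it is a nonzero constant on $\cS$. The numerator is a nonzero multiple of $x\mapsto\det(u-x)$. Thus the symbols of the $z_k$ are, up to a common factor, the coefficients of the characteristic polynomial on $\cS$.

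The center of $\rU(\g)$ maps isomorphically onto the center of $W$, and restriction identifies $\bC[\g]^{\mathrm{SO}_{2m}}$ with the Kazhdan associated graded algebra of the center of $W$ \cite[footnote to Question~5.1]{Pr07}. Let $\Pf\in\mathrm F_{2m}W$ be a central element whose symbol is the Pfaffian. The algebra $\bC[\g]^{\mathrm{SO}_{2m}}$ is freely generated by the Pfaffian and the coefficients of degrees $2,4,\dots,2m-2$ of the characteristic polynomial. Both statements follow.
\end{proof}

\end{document}
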